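\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{p}}
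\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\osc}{\mathrm{osc}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Lorentzian Liouville theory for all central charges $c>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a non-perturbative construction of Liouville theory in Lorentzian signature for every central charge $c>1$, including the strongly coupled range $1<c<25$. We first determine all local S-matrices for a scalar field with background charge which are unitary, causal and conformally covariant. Apart from the trivial one there is exactly one, up to a constant shift of the field, and it is given by Faddeev's quantum dilogarithm of a pair of screening charges. From it we obtain a conformally covariant quantum field theory on all connected $2$-dimensional globally hyperbolic spacetimes, satisfying Einstein causality and the time-slice axiom. On the Einstein cylinder this is a Haag--Kastler net with positive energy, whose Hilbert space decomposes into the continuous family of Virasoro representations predicted for Liouville theory.
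\end{abstract}

\tableofcontents

\section{Introduction}

Few interacting quantum field theories have been constructed in Lorentzian signature without recourse to formal power series. Two-dimensional conformal field theory (CFT) supplies many of them: theories with a discrete spectrum can be described by vertex operator algebras, and large classes of these are known to generate nets of von Neumann algebras \cite{CKLW}. The simplest interacting conformal Lagrangian, however, leads outside this setting. It is that of Liouville theory,
\begin{equation}\label{eq:lagrangian}
 \mathcal L=\frac1{4\pi}\partial_a\phi\,\partial^a\phi-\mu e^{2b\phi},
 \qquad Q=b+b^{-1},\qquad c=1+6Q^2,
\end{equation}
where the \emph{background charge} $Q$ couples $\phi$ linearly to the curvature. This theory has a continuous spectrum and no invariant vacuum vector.

For real $b<1$, that is for $c>25$, the Euclidean theory has been constructed and solved by probabilistic methods \cite{DKRV,GKRV,BGKRV}. These depend on $b$ being real. When $1<c<25$ the parameter $b$ lies on the unit circle, the potential is complex, and there is neither a path integral measure nor a small parameter. This \emph{strongly coupled} range has been studied since the work of Gervais and Neveu \cite{GN}. Faddeev, Kashaev and Volkov found a unitary lattice model for it \cite{FKV}, and Kashaev recovered the expected conformal weights from quantum Teichm\"uller theory \cite{Kas}. To our knowledge, no continuum Liouville theory has been constructed there in either signature. The Lorentzian operator approach, which goes back to Curtright and Thorn \cite{CT} and was developed furthest by Teschner \cite{Tes1,Tes2}, is formal even for real $b$. The recent Lorentzian construction of Chatterjee \cite{Cha} concerns the non-unitary timelike theory, and does not produce a Hilbert space.

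Perturbative algebraic quantum field theory (pAQFT) suggests a different route. There an interaction is specified by its \emph{local S-matrices}, and the interacting observables are built from these. For the sine-Gordon model the S-matrices can be summed \cite{BR,BFR}, and Buchholz and Fredenhagen have proposed taking their causal properties as the definition of a theory \cite{BF}. Crawford, Rejzner and Vicedo \cite{CRV} brought $2$-dimensional CFT into pAQFT, using the conformal version \cite{Pin} of local covariance \cite{BFV}. They quantised the free field, and named interacting and non-perturbative models as the aim of the programme. In this paper we carry that programme out for a single scalar field with background charge. For every $Q>0$ we prove the following.
\begin{itemize}
\item Up to a shift of $\phi$, there is exactly one non-trivial family of unitary, causal and conformally covariant S-matrices for causal diamonds (Theorem~\ref{thm:classification}). Its leading term at small coupling is the Liouville potential, together with its adjoint when $1<c<25$.
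\item These S-matrices define a conformally covariant theory on all connected $2$-dimensional globally hyperbolic spacetimes, satisfying Einstein causality and the time-slice axiom (Theorem~\ref{thm:functor}).
\item On the cylinder, the conformal group acts with central charge $c=1+6Q^2$ and positive energy. The representation is $\int_0^\infty V_k\otimes V_k\,dk$, where $V_k$ has lowest weight $k^2+Q^2/4$ (Theorem~\ref{thm:spectrum}). In particular the theory is not free.
\end{itemize}

The algebraic mechanism is not new. Teschner observed that the screening charges $\int e^{2bX}$ of adjacent intervals satisfy Weyl relations, and used the quantum dilogarithm to compute functions of their sum \cite[\S4]{Tes2}. Products of dilogarithms over a light-cone lattice appear in \cite{FKV}. The difficulty is analytic, and is most severe when $|b|=1$. The screening charge is then not symmetric, and it diverges on smooth vectors. We define it on vectors which are singular at the ends of the interval, and use a rigidity property of the Virasoro action to show that it is a normal operator with spectrum on a logarithmic spiral. The same property gives the uniqueness of the interaction.

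\section{Mathematical Preliminaries}

In this section we fix our conventions and collect the known facts that we need. We begin with the geometry, then describe the free field, first in its chiral form and then on the cylinder, and finish with the quantum dilogarithm.

Throughout, $Q>0$ is fixed and $b+b^{-1}=Q$. We take $b\in(0,1]$ if $Q\geq2$, and $|b|=1$ with $\im b>0$ if $Q<2$. Setting $\beta=\re b$, in both cases
\[
 |b|\leq1,\qquad 0<\beta\leq Q/2,\qquad bQ-b^2=1 .
\]

\subsection{Spacetimes}

The Einstein cylinder $\Cyl$ is the quotient of $\R^2$, with metric $du\,dv$, by $(u,v)\sim(u+2\pi,v-2\pi)$. We write $u=t-\theta$ and $v=t+\theta$. Let $\Diff$ be the group of smooth increasing diffeomorphisms $\chi$ of $\R$ with $\chi(u+2\pi)=\chi(u)+2\pi$. The \emph{conformal group} $G$ of $\Cyl$ consists of the maps $\kappa(u,v)=(\chi(u),\bar\chi(v))$ with $\chi,\bar\chi\in\Diff$.

An \emph{interval} will always be an open interval of length less than $2\pi$, and a \emph{diamond} is the image in $\Cyl$ of a product $I\times J$ of intervals. The group $G$ acts transitively on diamonds. The \emph{corners} of a diamond $D$ are its left and right vertices. Its causal complement $D'$ is the other diamond with the same corners.

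The objects of the category $\mathsf{CLoc}$ are the connected, oriented and time-oriented, globally hyperbolic Lorentzian $2$-manifolds. Its morphisms are the conformal embeddings which preserve both orientations and have causally convex image. Every object admits a morphism into Minkowski space or into $\Cyl$ \cite[\S3]{BGS}, and Minkowski space admits one into $\Cyl$.

\subsection{The Chiral Field}

Let $\cF$ be the Fock space of oscillators $[\alpha_m,\alpha_n^*]=\delta_{mn}$, $m,n\geq1$, and let $[q,p]=i/2$ on $L^2(\R)$. On $\cK=L^2(\R)\otimes\cF$ we define
\[
 X(u)=q+pu+X_\osc(u),\qquad
 X_\osc(u)=\sum_{n\geq1}\frac{\alpha_ne^{-inu}+\alpha_n^*e^{inu}}{\sqrt{2n}} .
\]
Then
\begin{equation}\label{eq:ccr}
 [X(u),X(u')]=-\frac{i\pi}2\sgn(u-u'),\qquad |u-u'|<2\pi,
\end{equation}
and the symmetrised vacuum two-point function of $X_\osc$ is $H(u,u')=-\frac12\log|2\sin\frac{u-u'}2|$. Let $\Psi_0$ be the product of a Gaussian with the vacuum of $\cF$. With $\Psi_0$ as its vacuum, $\cK$ is the Fock space over the space $\cS$ of real functions $h\in H^{1/2}_{\rm loc}(\R)$ for which $h(u+2\pi)-h(u)$ is constant. Each $h\in\cS$ has a Weyl operator $W(h)$, with
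\[
 W(h)XW(h)^*=X+h .
\]
The Weyl operators of smooth functions already act irreducibly.

There is a strongly continuous projective unitary representation $\Gamma$ of $\Diff$ on $\cK$ such that
\begin{equation}\label{eq:anomalous}
 \Gamma(\chi)X(u)\Gamma(\chi)^*=X(\chi(u))+\frac Q2\log\chi'(u).
\end{equation}
It is generated by $T={:}(\partial X)^2{:}-Q\partial^2X+Q^2/4$; see \cite{Seg,GW,BSM} and \cite[\S2.2]{Tes2}. It commutes with $p$, and in the fibre $p=k$ it is the irreducible representation $V_k$ of central charge $c=1+6Q^2$ and lowest weight $k^2+Q^2/4$. In particular $V_k\cong V_{-k}$. The antilinear part of the action of $\chi$ on $\cS$ is a smoothing operator. Consequently, $\Gamma(\chi)\Psi_0$ is obtained from $\Psi_0$ by applying the exponential of a polynomial of degree two in the creation operators, with rapidly decreasing coefficients.

For an interval $I$, let $\cA(I)$ be the von Neumann algebra generated by the $e^{iX(g)}$ with $g\in C_c^\infty(I)$ real and $\int g=0$. These are the Weyl operators of smooth periodic functions supported in $I$ modulo $2\pi$. We have
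\begin{equation}\label{eq:duality}
 \cA(I)=\{W(h):h\text{ is smooth, and constant on }I\}' .
\end{equation}
Indeed, by Araki's duality theorem \cite{Ara} the right-hand side is generated by the Weyl operators it contains. If $W(k)$ commutes with the constant shifts then $k$ is periodic, and if it commutes with $X(f)$ for all $f$ supported in the complementary interval then $k$ vanishes there. Such a $k$ is approximated in $H^{1/2}$ by smooth functions supported in $I$, by contracting its support and mollifying.

Let $k$ be smooth and periodic with $k(u)=u$ on $I$. Conjugating by the unitary which shifts $X_\osc$ by $-pk$ removes $p$ from the generators of $\cA(I)$. Thus $\cA(I)$ is the usual local algebra of the $U(1)$ current. By the Cayley transform, we may identify it with the algebra of $I$ in the vacuum representation of the current on the real line, where the vacuum state is
\begin{equation}\label{eq:linevacuum}
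 \omega\big(e^{iX(g)}\big)=\exp\Big(\frac14\iint g(u)g(u')\log|u-u'|\,du\,du'\Big).
\end{equation}

\subsection{The Free Field on the Cylinder}

On $\cH=L^2(\R)\otimes\cF\otimes\cF$, with $[\phi_0,P]=i$, the free massless field is
\[
 \phi(u,v)=\phi_0+Pt+X_\osc(u)+\bar X_\osc(v).
\]
Let $\fA_0(D)$ be the von Neumann algebra generated by the Weyl operators of $\phi$ in the diamond $D$. It is also generated by the Weyl operators of the Cauchy data on any smooth spacelike Cauchy surface of $D$, and the argument for \eqref{eq:duality} gives $\fA_0(D')=\fA_0(D)'$. Writing $\sP=P/2$, the group $G$ acts on $\cH$ by
\[
 U_0=\int_\R^\oplus V_k\otimes V_k\,dk,\qquad k=\sP ,
\]
which sends $\phi$ to $\phi\circ\kappa+\frac Q2\log(\chi'\bar\chi')$.

The field $\phi$ factorises locally into chiral halves. On $\cK\otimes\cK\cong L^2(\R,dw)\otimes\cH$, where $w=1\otimes p-p\otimes1$, we have
\[
 \hat\phi(u,v):=X(u)\otimes1+1\otimes X(v)=\phi(u,v)+w\theta .
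\]
Given $D=I\times J$, choose a smooth solution $k$ of the wave equation on $\Cyl$ which equals $\theta$ on $D$. Conjugating by the unitary which shifts $\phi$ by $-wk$ turns $\hat\phi$ into $\phi$ on $D$. Hence $\hat\phi\mapsto\phi$ extends to a normal isomorphism $\pi_D$ from the algebra generated by $\hat\phi$ in $I\times J$ onto $\fA_0(D)$. As one checks on generators, these isomorphisms are compatible with inclusions of diamonds and intertwine $\Gamma\otimes\Gamma$ with $U_0$.

\subsection{The Quantum Dilogarithm}

Faddeev's quantum dilogarithm is defined for $|\im z|<Q/2$ by
\[
 \Phi(z)=\exp\Big(\frac14\int_{\R+i0}\frac{e^{-2izs}}{\sinh(bs)\sinh(s/b)}\frac{ds}s\Big).
\]
We call two self-adjoint operators $(x,y)$ a \emph{Weyl pair} if they satisfy $[x,y]=i/2\pi$ in Weyl form. The following properties hold for all our values of $b$; see the appendix of \cite{FKV}.
\begin{itemize}
\item[\textbf{D1}] $\Phi$ is meromorphic, with zeros at $-iQ/2-imb-in/b$ for $m,n\geq0$ and poles at the opposite points. On the real line, $|\Phi|=1$.
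\item[\textbf{D2}] $\Phi(z-ib/2)=(1+e^{2\pi bz})\Phi(z+ib/2)$ and $\Phi(z)\Phi(-z)=\Phi(0)^2e^{i\pi z^2}$.
\item[\textbf{D3}] $\Phi(z)-1$ decays exponentially as $\re z\to-\infty$, uniformly in horizontal strips.
\item[\textbf{D4}] Every Weyl pair satisfies the pentagon identity $\Phi(y)\Phi(x)=\Phi(x)\Phi(x+y)\Phi(y)$.
\item[\textbf{D5}] Away from $t=0$, the Fourier transform $\int e^{-2\pi itz}\Phi(z)^{-1}dz$ is a non-zero constant multiple of $e^{i\pi t^2}\Phi(t-iQ/2)^{-1}$.
\end{itemize}
For a Weyl pair we define the self-adjoint operator
\begin{equation}\label{eq:oplus}
 x\oplus y:=\Phi(x-y)^{-1}\,y\,\Phi(x-y).
\end{equation}

\begin{lemma}\label{lem:oplus}
Let $(x,y)$ be a Weyl pair.
\begin{enumerate}
\item $\Phi(x\oplus y)=\Phi(x)\Phi(y)$.
\item The normal operator $e^{2\pi b(x\oplus y)}$ extends the operator sum $e^{2\pi bx}+e^{2\pi by}$.
\item If Weyl pairs $(x_n,y_n)$ converge to a pair of self-adjoint operators in the strong resolvent sense, then the limit is a Weyl pair $(x,y)$, and $x_n\oplus y_n\to x\oplus y$ in the same sense.
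\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=x-y$, so that $(w,y)$ is a Weyl pair. The first claim is \textbf{D4} for this pair. The third holds because the unitary groups of $x_n$, $y_n$ and $x_n-y_n$ converge strongly.

For the second, let $w$ act by multiplication and $y$ as $\frac1{2\pi i}\partial_w$. The domain of $e^{2\pi by}$ is the Hardy space $H^2$ of the strip $-\beta<\im w<0$, on which it acts by $\psi\mapsto\psi(\,\cdot-ib)$. Since $x=e^{-i\pi w^2}ye^{i\pi w^2}$, the domain of $e^{2\pi bx}$ consists of those $\psi$ with $e^{i\pi w^2}\psi\in H^2$, and
\[
 (e^{2\pi bx}\psi)(w)=e^{2\pi b(w-ib/2)}\psi(w-ib).
\]
By \textbf{D1}--\textbf{D3}, $\Phi$ is holomorphic on the closed strip and is bounded there by a multiple of $1+|e^{i\pi w^2}|$. So if $\psi$ lies in both domains then $\Phi\psi\in H^2$, and by \textbf{D2}
\[
 \big(\Phi(w)^{-1}e^{2\pi by}\Phi(w)\psi\big)(w)=\big(1+e^{2\pi b(w-ib/2)}\big)\psi(w-ib). \qedhere
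\]
\end{proof}

\section{Screening Charges}

We now turn to the operators $\int_I{:}e^{2bX(u)}{:}\,du$. We first define them as sesquilinear forms, where their covariance is manifest, and find a dense set of vectors on which they act. We then show that their closures are normal, and that they add according to \eqref{eq:oplus}.

\subsection{The Exponential Field}

We call $W(h)\Gamma(\chi)\Psi_0$, for $h\in\cS$ and $\chi\in\Diff$, a \emph{Gaussian vector}, and write $\cD$ for the span of such vectors. Given two Gaussian vectors $\psi',\psi$, there is a function $m$ in the complexification of $\cS$ and a smooth symmetric kernel $r$ such that
\begin{equation}\label{eq:gaussian}
 \langle\psi',e^{\lambda X(f)}\psi\rangle=\langle\psi',\psi\rangle\exp\Big(\lambda m(f)+\frac{\lambda^2}2(H+r)(f,f)\Big)
\end{equation}
for all real test functions $f$ and $\lambda\in\C$. For $\psi'=\Psi_0$ this follows by normal ordering from the form of $\Gamma(\chi)\Psi_0$. The general case follows because \eqref{eq:gaussian} keeps its form when one unitary is applied to both vectors. Applying $W(h)^*$ adds $h$ to $m$. Applying $\Gamma(\chi)^*$ replaces $H+r$ by its pullback under $\chi$, so that
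\begin{equation}\label{eq:mr}
 m\mapsto m\circ\chi+\frac Q2\log\chi',\qquad r(u,u)\mapsto r(\chi(u),\chi(u))-\frac12\log\chi'(u).
\end{equation}

Let $\rho_\epsilon$ be an even, positive mollifier of width $\epsilon$, and put
\[
 E_\epsilon(u)=e^{-2b^2H(\rho_\epsilon,\rho_\epsilon)}\,e^{2bX(\rho_\epsilon(\cdot-u))} .
\]
This is ordering with respect to the Hadamard parametrix, as in \cite{CRV}. The exponential of an $H^{1/2}$ function lies in $L^s_{\rm loc}$ for every $s<\infty$, by Trudinger's inequality. By Jensen's inequality, the exponentials of its mollifications are then bounded in each of these spaces. Hence, for compactly supported $f\in\bigcap_{s<\infty}L^s$, the limit
\[
 \fv_b(f)(\psi',\psi):=\lim_{\epsilon\to0}\int f(u)\langle\psi',E_\epsilon(u)\psi\rangle\,du
 =\langle\psi',\psi\rangle\int f(u)\,e^{2bm(u)+2b^2r(u,u)}\,du
\]
exists. It defines a sesquilinear form on $\cD$, whose adjoint form is $\fv_{\bar b}(\bar f)$. From \eqref{eq:mr} and $bQ-b^2=1$ we obtain
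\begin{equation}\label{eq:formcov}
\begin{aligned}
 \fv_b(f)\big(W(h)^*\psi',W(h)^*\psi\big)&=\fv_b(fe^{2bh})(\psi',\psi),\\
 \fv_b(f)\big(\Gamma(\chi)^*\psi',\Gamma(\chi)^*\psi\big)&=\fv_b(f\circ\chi^{-1})(\psi',\psi).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:bound}
Let $I$ be an interval. There is a bounded linear map $\Xi$, from the functions in $H^{1/2}(\R)$ supported in $\bar I$ to $\cK$, such that $\fv_b(f)(\psi',\Psi_0)=\langle\psi',\Xi f\rangle$ for all $\psi'\in\cD$.
\end{lemma}

\begin{proof}
The vector $E_\epsilon(u)\Psi_0$ is the product of a smooth function $\gamma(u)\in L^2(\R)$, which does not depend on $\epsilon$, and a coherent vector in $\cF$. The inner product of the coherent vectors at $u$ and $u'$ is
\[
 \exp\Big(2|b|^2\sum_{n\geq1}\frac{|\hat\rho_\epsilon(n)|^2}ne^{-in(u-u')}\Big)=\sum_{n\geq0}c_n^\epsilon e^{-in(u-u')}.
\]
As $|b|\leq1$ and $|\hat\rho_\epsilon|\leq1$, comparison with the series of $(1-z)^{-2}$ gives $0\leq c^\epsilon_n\leq n+1$. Therefore
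\[
 \Big\|\int f(u)E_\epsilon(u)\Psi_0\,du\Big\|^2\leq\sum_{n\geq0}(n+1)\Big\|\int f(u)\gamma(u)e^{inu}du\Big\|^2\leq\mathrm{const}\cdot\|f\|_{H^{1/2}}^2,
\]
uniformly in $\epsilon$. We take $\Xi f$ to be the weak limit.
\end{proof}

Let $\cD_I$ be the space of $\psi\in\cD$ for which the functional $\fv_b(1_I)(\,\cdot\,,\psi)$ is bounded, and let $A_I^0\psi$ be the vector representing it. The function $1_I$ just fails to lie in $H^{1/2}$, so we shall repair it with a singular shift. For $w\in\R$, let $\sigma_w\leq0$ be a periodic function, smooth away from $w+2\pi\mathbb Z$, with
\[
 \sigma_w(u)=-\big|\log|u-w|\big|^{1/3}\quad\text{near }w .
\]
A function $g(|u-w|)$ is in $H^{1/2}$ near $w$ if $\int_0s|g'(s)|^2ds<\infty$. If also $\int_0|g(s)|^2ds/s<\infty$, then so is its product with the indicator function of either side of $w$. Both statements follow by extending to a half-plane in polar coordinates. Thus $\sigma_w\in\cS$ and, since $\beta>0$, the functions $1_{\pm(u-w)>0}\,e^{2b\delta\sigma_w}$ are locally in $H^{1/2}$ for every $\delta>0$.

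Now let $I=(u_0,u_1)$ and $h=k+\sigma_{u_0}+\sigma_{u_1}$, with $k\in\cS$ smooth. By \eqref{eq:formcov} and Lemma~\ref{lem:bound}, $W(h)^*\Psi_0\in\cD_I$ and
\begin{equation}\label{eq:action}
 A_I^0\,W(h)^*\Psi_0=W(h)^*\,\Xi\big(1_Ie^{2bh}\big).
\end{equation}
These vectors are total, by irreducibility. The same holds with $\bar b$ in place of $b$, so $A_I^0$ has a densely defined adjoint. It is not zero, because its expectation value in $W(h)^*\Psi_0$ is the integral over $I$ of $e^{2bk}$ against a fixed non-zero function.

\begin{definition}[Screening Charge]
The \emph{screening charge} $A_I$ is the closure of $A_I^0$.
\end{definition}

\subsection{Normality}

Let $\cG_I$ be the group generated by the $\Gamma(\chi)$ for which $\chi$ fixes both endpoints of $I$, and the $W(h)$ for which $h$ is smooth and constant on $I$. The following proposition is the key to our construction. Its proof is given in Appendix~\ref{app:rigidity}.

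\begin{prop}[Rigidity]\label{prop:rigidity}
The group $\cG_I$ acts irreducibly on $\cK$.
\end{prop}

\begin{prop}\label{prop:normal}
There are self-adjoint operators $a_I$, and a phase $C$ independent of $I$, such that $A_I=Ce^{2\pi ba_I}$. They satisfy
\begin{equation}\label{eq:acov}
 \Gamma(\chi)a_I\Gamma(\chi)^*=a_{\chi(I)},\qquad W(h)a_IW(h)^*=a_I+\frac{h|_I}\pi,
\end{equation}
for all $\chi\in\Diff$ and all smooth $h$ which are constant on $I$. Every dense $\cG_I$-invariant subspace of $\cD_I$ is a core for $A_I$.
\end{prop}

\begin{proof}
By \eqref{eq:formcov}, $\cD_I$ is $\cG_I$-invariant. Let $A$ be the closure of the restriction of $A_I^0$ to a dense invariant subspace. Then $A\neq0$, it commutes with the diffeomorphisms in $\cG_I$, and $W(h)AW(h)^*=e^{2bs}A$ when $h|_I=s$. By uniqueness of the polar decomposition $A=Y|A|$, both factors commute with these diffeomorphisms, and
\[
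 W(h)|A|W(h)^*=e^{2\beta s}|A|,\qquad W(h)YW(h)^*=e^{2is\im b}\,Y .
\]
The non-zero projections $Y^*Y$ and $YY^*$ therefore commute with $\cG_I$, and are equal to $1$ by Proposition~\ref{prop:rigidity}. We may thus define $a=(2\pi\beta)^{-1}\log|A|$, and $W(h)$ shifts it by $s/\pi$. The unitary $Ye^{-2\pi i(\im b)a}$ commutes with $\cG_I$, so it is a phase $C$, and $A=Ce^{2\pi ba}$.

This applies to $A_I$ itself. A normal operator has no proper normal extension, so every $A$ as above equals $A_I$. Finally $\Gamma(\chi)A_I\Gamma(\chi)^*=A_{\chi(I)}$ by \eqref{eq:formcov}, which gives the first identity in \eqref{eq:acov} and shows that $C$ is independent of $I$.
\end{proof}

\subsection{Additivity}

Let $f\in C_c^\infty(I)$ be real with $\int f=1$. The operators $\pi a_I$ and $X(f)$ are shifted in the same way by every $W(h)$ with $h$ constant on $I$. Hence \eqref{eq:duality} gives
\begin{equation}\label{eq:local}
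 e^{2\pi ita_I}\in e^{2itX(f)}\cA(I),\qquad t\in\R .
\end{equation}

\begin{prop}\label{prop:additive}
Let $I=(u_0,u_2)$ be an interval, divided into $I_1=(u_0,u_1)$ and $I_2=(u_1,u_2)$. Then $(a_{I_1},a_{I_2})$ is a Weyl pair, and $a_I=a_{I_1}\oplus a_{I_2}$.
\end{prop}

\begin{proof}
Choose $f_j$ in $I_j$ as above. By \eqref{eq:ccr}, each algebra $\cA(I_j)$ commutes with the field $X$ in the other interval. So \eqref{eq:local} shows that $(a_{I_1},a_{I_2})$ has the same Weyl relations as $(X(f_1)/\pi,X(f_2)/\pi)$, which is a Weyl pair.

Consider the vectors $\psi=\Gamma(\chi)W(h)^*\Psi_0$, where $\chi$ fixes $u_0$ and $u_2$, and $h=k+\sigma_{u_0}+\sigma_{u_2}$ with $k$ smooth. They span a dense $\cG_I$-invariant subspace of $\cD_I$, and hence a core for $A_I$. Given such a $\psi$, let $w=\chi^{-1}(u_1)$, take $\sigma_w$ to vanish near $u_0$ and $u_2$, and put
\[
 \psi_\delta=\Gamma(\chi)W(h+\delta\sigma_w)^*\Psi_0,\qquad\delta>0.
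\]
By \eqref{eq:formcov} and Lemma~\ref{lem:bound}, $\psi_\delta\in\cD_{I_1}\cap\cD_{I_2}$, and $A_I\psi_\delta=A_{I_1}\psi_\delta+A_{I_2}\psi_\delta$ because the forms are additive. The function $s\mapsto e^{2bs}$ is Lipschitz for $s\leq0$, so $\|e^{2b\delta\sigma_w}-1\|_{H^{1/2}}=O(\delta)$. As in \eqref{eq:action}, it follows that $\psi_\delta\to\psi$ and $A_I\psi_\delta\to A_I\psi$ when $\delta\to0$.

Thus $\cD_{I_1}\cap\cD_{I_2}$ is a core for $A_I$, and on it $A_I$ agrees with $Ce^{2\pi b(a_{I_1}\oplus a_{I_2})}$ by Lemma~\ref{lem:oplus}. Both operators are normal, so they are equal. Taking the logarithm of the modulus gives the result.
\end{proof}

\section{Conformally Covariant Interactions}

We can now return to two dimensions. Formally, the local S-matrix of an interaction $\mathcal L_{\rm int}$ in a region $D$ is the time-ordered exponential of $i\int_D\mathcal L_{\rm int}$. We take its characteristic properties as a definition.

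\begin{definition}[Conformal Interaction]
A \emph{conformal interaction} is a family of unitaries $S(D)$ on $\cH$, one for each diamond, with the following properties.
\begin{enumerate}
\item $S(D)\in\fA_0(D)$. \hfill(\emph{Locality})
\item $U_0(\kappa)S(D)U_0(\kappa)^*=S(\kappa D)$ for all $\kappa\in G$. \hfill(\emph{Covariance})
\item If a null line cuts $D$ into an earlier diamond $D_1$ and a later diamond $D_2$, then $S(D)=S(D_2)S(D_1)$. \hfill(\emph{Causality})
\end{enumerate}
\end{definition}

Let $D=I\times J$. By \eqref{eq:local}, the operator $a_I\otimes1+1\otimes a_J$ is affiliated with the algebra generated by $\hat\phi$ in $I\times J$. We may therefore define
\[
 z_D=\pi_D(a_I\otimes1+1\otimes a_J),
\]
a self-adjoint operator affiliated with $\fA_0(D)$. By \eqref{eq:acov},
\begin{equation}\label{eq:zcov}
 U_0(\kappa)z_DU_0(\kappa)^*=z_{\kappa D},\qquad e^{isP}z_De^{-isP}=z_D+s/\pi .
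\end{equation}
The first identity shows that $z_D$ does not depend on the lift of $D$ to $\R^2$, and that it depends continuously on $D$ in the strong resolvent sense. The second says that $(z_D,\sP)$ is a Weyl pair. If $D$ is cut into $D_1$ and $D_2$ as in the definition, then $(z_{D_1},z_{D_2})$ is a Weyl pair and
\begin{equation}\label{eq:zadd}
 z_D=z_{D_1}\oplus z_{D_2}.
\end{equation}
This follows from Proposition~\ref{prop:additive}, since adding a commuting operator to both $x$ and $y$ in \eqref{eq:oplus} adds it to $x\oplus y$.

\begin{theorem}\label{thm:classification}
For every $Q>0$, the conformal interactions are precisely $S\equiv1$ and
\begin{equation}\label{eq:S}
 S_\nu(D)=\Phi(z_D+\nu)^{-1},\qquad\nu\in\R .
\end{equation}
The families $S_\nu$ are carried into one another by constant shifts of $\phi$.
\end{theorem}

\begin{proof}
The family $S_\nu$ is local and covariant because $z_D$ is, and it is causal by \eqref{eq:zadd} and Lemma~\ref{lem:oplus}. The last statement follows from \eqref{eq:zcov}.

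For the converse, let $\mathcal P_I$ be the commutant of the $\Gamma(\chi)$ with $\chi$ fixing the endpoints of $I$ and the $W(h)$ with $h$ smooth and zero on $I$. The constant shifts act on $\mathcal P_I$, and their fixed points are scalars by Proposition~\ref{prop:rigidity}. Moreover, $\mathcal P_I$ contains the unitary group $e^{ita_I}$, on which the shifts act by the characters of $\R$. In this situation, Landstad's theorem \cite{Lan} states that the algebra is generated by the fixed points and the unitary group. Hence $\mathcal P_I=\{a_I\}''$.

Let $S$ be a conformal interaction and $D=I\times J$. By locality and covariance, $\pi_D^{-1}S(D)$ lies in $\mathcal P_I\otimes\mathcal P_J$, so it is a function of $a_I\otimes1$ and $1\otimes a_J$. It is invariant under opposite constant shifts of the two chiral fields, so it is a function of their sum. Thus $S(D)=F(z_D)$ with $|F|=1$, and by covariance $F$ is independent of $D$. Causality and \eqref{eq:zadd} now read
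\begin{equation}\label{eq:functional}
 F(x\oplus y)=F(y)F(x)
\end{equation}
for a Weyl pair $(x,y)$. We show in Appendix~\ref{app:functional} that the only solutions are $F=1$ and $F=\Phi(\,\cdot+\nu)^{-1}$.
\end{proof}

\begin{remark}
To compare \eqref{eq:S} with \eqref{eq:lagrangian}, note that
\[
 \mathcal V_D:=\tfrac12\pi_D(A_I\otimes A_J)=\tfrac12C^2e^{2\pi bz_D}
\]
is the operator $\int_D{:}e^{2b\phi}{:}\,d\mathrm{Vol}$. Suppose that $b\neq1$, and put $\mu=C^{-2}e^{2\pi b\nu}/\sin\pi b^2$. The behaviour of $\log\Phi$ at $-\infty$ is given by the residues at $s=i\pi b^{\pm1}$ in its defining integral. By dominated convergence, for $\psi$ in the domain of $\mathcal V_D$ and $\nu\to-\infty$,
\[
 S_\nu(D)\psi=
 \begin{cases}
 \psi-i\mu\mathcal V_D\psi+o(\mu), & c>25,\\
 \psi-i(\mu\mathcal V_D+\bar\mu\mathcal V_D^*)\psi+o(\mu), & 1<c<25 .
 \end{cases}
\]
For $c>25$ the form $\fv_b(1_I)$ is positive, so $C=1$ and $\mu>0$. In particular, there is no conformal interaction with negative cosmological constant. For $1<c<25$ we have $\bar b=1/b$, so the second term is the dual potential $e^{2\phi/b}$, as expected from \cite{FKV,Tes1}.
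\end{remark}

\section{The Interacting Theory}

From now on we fix $\nu$ and write $S=S_\nu$. We first use the S-matrices to evolve between Cauchy surfaces of the cylinder, which yields the interacting action of $G$ and the local algebras. We then pass to arbitrary spacetimes, and finally determine the spectrum.

\subsection{The Action of the Conformal Group}

A \emph{staircase} is a closed achronal curve which winds once around $\Cyl$ and consists of finitely many null segments. A \emph{grid} is a finite set of null lines containing at least two in each direction. It cuts $\Cyl$ into diamonds, which we call its \emph{cells}. The causal relation partially orders the cells, and incomparable cells are spacelike separated.

Let $\Sigma'$ be a staircase in the causal future of a staircase $\Sigma$. Choose a grid containing both, list the cells between them as $D_1,\dots,D_n$ compatibly with the causal order, and set
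\[
 S(\Sigma',\Sigma)=S(D_n)\cdots S(D_1).
\]
Any two such lists are related by transpositions of adjacent incomparable cells, whose S-matrices commute. Adding a line to the grid replaces some factors $S(D)$ by the two factors in the causality axiom, and produces an admissible list for the finer grid. So $S(\Sigma',\Sigma)$ is independent of both choices. For arbitrary staircases we put $S(\Sigma',\Sigma)=S(\Sigma',\Sigma_-)S(\Sigma,\Sigma_-)^*$, where $\Sigma_-$ is any staircase in the past of both. Then
\begin{equation}\label{eq:cocycle}
 S(\Sigma'',\Sigma')S(\Sigma',\Sigma)=S(\Sigma'',\Sigma),\qquad
 U_0(\kappa)S(\Sigma',\Sigma)U_0(\kappa)^*=S(\kappa\Sigma',\kappa\Sigma).
\end{equation}
As a reference we take the staircase $\Sigma_0$ which forms the past boundary of the square $(0,2\pi)^2$, and define
\[
 U(\kappa)=S(\Sigma_0,\kappa\Sigma_0)\,U_0(\kappa).
\]

\begin{prop}\label{prop:U}
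$U$ is a strongly continuous projective unitary representation of $G$, with the same multiplier as $U_0$. Both of its central charges equal $1+6Q^2$, and the generators $L_0,\bar L_0$ of translations in $u$ and $v$ are positive.
\end{prop}

\begin{proof}
The group law and the multiplier follow from \eqref{eq:cocycle}, and the multiplier determines the central charges. It suffices to check continuity at one element $\kappa$, which we choose so that $\kappa\Sigma_0$ shares no null line with $\Sigma_0$. For $\kappa'$ near $\kappa$, the pair $(\Sigma_0,\kappa'\Sigma_0)$ is the image of $(\Sigma_0,\kappa\Sigma_0)$ under an element of $G$ near the identity. Continuity then follows from \eqref{eq:cocycle} and the continuity of $U_0$.

If $\chi(0)=\bar\chi(0)=0$ then $\kappa\Sigma_0=\Sigma_0$, and so $U(\kappa)=U_0(\kappa)$. This applies to the parabolic subgroup fixing $0$ in each M\"obius group, whose generator is therefore positive. For a unitary representation of the universal cover of $PSL(2,\R)$, this is equivalent to positivity of $L_0$.
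\end{proof}

\subsection{Local Algebras}

\begin{definition}[The Liouville Net]
For a diamond $D$, let $\Sigma$ be a staircase passing through both of its corners, and set
\[
 \fA(D)=S(\Sigma_0,\Sigma)\,\fA_0(D)\,S(\Sigma,\Sigma_0).
\]
For an open set $O\subseteq\Cyl$, let $\fA(O)$ be the von Neumann algebra generated by the $\fA(D)$ with $D\subseteq O$.
\end{definition}

Any two staircases $\Sigma,\Sigma'$ through the corners of $D$ lie in the closure of $D\cup D'$. Hence $S(\Sigma',\Sigma)$ is a product of unitaries from $\fA_0(D)$ and $\fA_0(D')$, and $\fA(D)$ does not depend on $\Sigma$.

\begin{prop}\label{prop:net}
The algebras $\fA(D)$ have the following properties.
\begin{enumerate}
\item If $D_1\subseteq D_2$, then $\fA(D_1)\subseteq\fA(D_2)$.
\item $\fA(D')=\fA(D)'$. In particular, the algebras of spacelike separated open sets commute.
\item $U(\kappa)\fA(D)U(\kappa)^*=\fA(\kappa D)$. If $\kappa$ is the identity on $D$, then $U(\kappa)$ commutes with $\fA(D)$.
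\item Let $B$ be a compact, smooth, acausal spacelike curve in an open set $O$. If $B$ is an arc, and $D_B$ is the diamond around it with its endpoints as corners, then $\fA(D_B)\subseteq\fA(O)$. If $B$ is closed, then $\fA(O)=B(\cH)$.
\end{enumerate}
\end{prop}

\begin{proof}
The corners of two nested diamonds lie on a common staircase, as do those of $D$ and $D'$. So the first two statements reduce to those for the free field.

By \eqref{eq:cocycle} we have $U(\kappa)S(\Sigma_0,\Sigma)=S(\Sigma_0,\kappa\Sigma)U_0(\kappa)$, which gives covariance. If $\kappa$ is the identity on $D$, then $U_0(\kappa)$ commutes with $\fA_0(D)$. So does $S(\Sigma,\kappa\Sigma)$, because the two staircases agree in $\bar D$. This proves the third statement.

For the last, divide $B$ by points $e_0,\dots,e_n$, so finely that each diamond $D_j$ with corners $e_{j-1},e_{j+1}$ lies in $O$. There is a staircase $\Sigma$ through all of the $e_j$, and we use it to define each $\fA(D_j)$, as well as $\fA(D_B)$. It remains to see that the $\fA_0(D_j)$ generate $\fA_0(D_B)$, or $B(\cH)$ when $B$ is closed. This follows by applying a partition of unity to the Cauchy data on $B$.
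\end{proof}

\subsection{Arbitrary Spacetimes}

For each $M\in\mathsf{CLoc}$ choose a morphism $\iota_M:M\to\Cyl$, with $\iota_\Cyl$ the identity. We define $\fL(M)$ to be the norm closure of the union of the algebras $\fA(\iota_MO)$, where $O$ runs over the connected, relatively compact open subsets of $M$.

\begin{theorem}\label{thm:functor}
For every $c>1$, the assignment $\fL$ extends to a functor from $\mathsf{CLoc}$ to unital $C^*$-algebras and injective homomorphisms. It satisfies Einstein causality: morphisms with spacelike separated images are sent to homomorphisms with commuting images. It also satisfies the time-slice axiom: a morphism whose image contains a Cauchy surface is sent to an isomorphism. Up to natural isomorphism, $\fL$ depends neither on the $\iota_M$ nor on $\nu$.
\end{theorem}

\begin{proof}
We identify each spacetime with its image in $\Cyl$. By causal convexity, a null line of $\Cyl$ meets $M$ in a connected set. Each of the two families of null geodesics of $M$ is therefore parametrised by an open arc of $\R/2\pi\mathbb Z$, or by the whole circle. A morphism $j:M\to N$ induces orientation-preserving embeddings of these parameter spaces. On compact subsets, such embeddings extend to diffeomorphisms of the circle. The coordinates $(u,v)$ modulo $2\pi$ define a covering map of $\Cyl$ onto the torus. Lifting along it, we see that on each $O$ as above, $j$ agrees with some $\kappa\in G$.

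We define $\fL(j)$ on $\fA(O)$ to be $\Ad U(\kappa)$. By the third part of Proposition~\ref{prop:net}, this is independent of $\kappa$. It is therefore compatible with enlarging $O$ and with composition, and it is isometric. The same construction identifies the functors obtained from different choices of the $\iota_M$, while the constant shifts of $\phi$, which commute with $U_0$, identify those obtained from different $\nu$. Subsets which are spacelike separated in $N$ remain so in $\Cyl$, by causal convexity, and this gives Einstein causality.

For the time-slice axiom we may assume that $j$ is an inclusion $M\subseteq N$. A smooth spacelike Cauchy surface $B$ of $M$ is then a Cauchy surface of $N$, and is acausal in $\Cyl$. If $B$ is closed, both algebras are $B(\cH)$ by the last part of Proposition~\ref{prop:net}. Otherwise, let $O$ be relatively compact in $N$. The points of $B$ causally related to $\bar O$ form a compact set, which lies in the interior of a compact arc $B_1\subset B$. Then $O\subseteq D_{B_1}$, and so $\fA(O)\subseteq\fA(D_{B_1})\subseteq\fA(O_1)$ for any relatively compact neighbourhood $O_1$ of $B_1$ in $M$. Hence $\fL(N)=\fL(M)$.
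\end{proof}

\subsection{The Spectrum}

It remains to identify the representation $U$. We shall reduce this to a scattering problem with one degree of freedom, for the operator which represents a Dehn twist in quantum Teichm\"uller theory. Only here do we need the following result.

\begin{theorem}[Kashaev \cite{Kas}]\label{thm:kashaev}
Let $b$ be real or of modulus one, and let $\hat k=\frac1{2\pi i}\partial_k$ on $L^2(\R,dk)$. For $s>0$, put
\[
 \psi_s(k)=\frac{\Phi(s+k+iQ/2-i0)}{\Phi(s-k-iQ/2+i0)}\,e^{-2\pi is(k+iQ/2)} .
\]
Then $(\mathcal U\eta)(s)=\int\overline{\psi_s(k)}\eta(k)\,dk$ extends to a unitary onto $L^2\big(\R_+,\,4\sinh(2\pi bs)\sinh(2\pi s/b)\,ds\big)$, which carries $e^{2\pi ik^2}\Phi(k+\hat k)$ to multiplication by $e^{2\pi is^2}$.
\end{theorem}

For real $b$, the spectral theory of this transform is developed further in \cite{FT}.

\begin{theorem}\label{thm:spectrum}
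For every $c>1$, the representation $U$ is unitarily equivalent to
\[
 \int_{(0,\infty)}^\oplus V_k\otimes V_k\,dk .
\]
\end{theorem}

\begin{proof}
The element $\zeta(u,v)=(u+2\pi,v)$ is central in $G$. With a suitable choice of phase, $\sT_0:=U_0(\zeta)=e^{2\pi i\sP^2}$. This commutes with $U_0(G)$, so $\sT:=U(\zeta)$ commutes with $U(G)$.

We first compute $\sT$. The region between $\Sigma_0$ and $\zeta\Sigma_0$ is the square $(0,2\pi)^2$, which is the limit of the diamonds $D_\epsilon=(0,2\pi-\epsilon)^2$. The lines $u=\pi$ and $v=\pi$ cut $D_\epsilon$ into four diamonds, each of which converges to a diamond as $\epsilon\to0$. By \eqref{eq:zadd} and the third part of Lemma~\ref{lem:oplus}, $z_{D_\epsilon}+\nu$ converges to a self-adjoint operator $x$, and $(x,\sP)$ is a Weyl pair. Writing $S(D_\epsilon)$ as a product of four factors and taking the limit gives $S(\zeta\Sigma_0,\Sigma_0)=\Phi(x)^{-1}$. Hence
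\[
 \sT=\Phi(x)\,\sT_0 .
\]

Next we construct a wave operator. Let $\cH_+$ be the spectral subspace $\sP>0$, and let $(z,\sP)$ be any Weyl pair. Suppose that the wave function of $\eta$, in the representation of this pair in which $\sP$ is diagonal, is smooth and has compact support in $(0,\infty)$. We have $\sT_0^{-n}z\sT_0^n=z-2n\sP$. By non-stationary phase, the part of $\sT_0^n\eta$ with $z>-\delta n$ has norm $O(n^{-2})$, for some $\delta>0$. Together with \textbf{D3}, this gives
\begin{equation}\label{eq:cook}
 \big\|(\Phi(z)-1)\sT_0^n\eta\big\|=O(n^{-2}),\qquad n\to\infty .
\end{equation}
By density, $(\Phi(z)-1)\sT_0^n\to0$ strongly on $\cH_+$. Taking $z=x$, the increments of $\sT^{-n}\sT_0^n\eta$ are summable, so
\[
 \sM=\lim_{n\to\infty}\sT^{-n}\sT_0^n
\]
exists as an isometry $\cH_+\to\cH$. For $\kappa\in G$ and $\eta\in\cH_+$,
\[
 U(\kappa)\sT^{-n}\sT_0^n\eta=\sT^{-n}S(\Sigma_0,\kappa\Sigma_0)\,\sT_0^nU_0(\kappa)\eta .
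\]
Here $S(\Sigma_0,\kappa\Sigma_0)$ is a finite product of unitaries $\Phi(z_D+\nu)^{\pm1}$, and \eqref{eq:cook} applies to each of them. In the limit we obtain $U(\kappa)\sM=\sM U_0(\kappa)$.

Finally we show that $\sM$ is onto. By the Stone--von Neumann theorem, it suffices to treat the irreducible Weyl pair $(x,\sP)$. Put $k=-\sP$ and $\hat k=x-\sP$. Then $\sT=\sT_0\Phi(x-2\sP)=e^{2\pi ik^2}\Phi(k+\hat k)$. For $\eta\in C_c^\infty(-\infty,0)$, Theorem~\ref{thm:kashaev} gives
\[
 (\mathcal U\sT^{-n}\sT_0^n\eta)(s)=\int\overline{\psi_s(k)}\,e^{2\pi in(k^2-s^2)}\eta(k)\,dk .
\]
On the support of $\eta$, the distribution $\overline{\psi_s}$ is the sum of a smooth function and a multiple of $(k+s+i0)^{-1}$. The phase has no critical point there. So, by the Riemann--Lebesgue lemma and the residue at $k=-s$, the integral converges to $\gamma(s)\eta(-s)$, for a function $\gamma$ which does not depend on $\eta$. Thus $\mathcal U\sM$ is a reflection followed by a multiplication operator. Being isometric, it is onto, and so is $\sM$. Hence $U$ is equivalent to the restriction of $U_0$ to $\cH_+$.
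\end{proof}

\begin{corollary}
The theory $\fL$ is not isomorphic to the free field with any background charge. On the cylinder $L_0,\bar L_0\geq Q^2/4$, so there is no M\"obius invariant vector.
\end{corollary}

\begin{proof}
An isomorphism of the theories would make the two actions of $G$ on $B(\cH)$ conjugate. The central charges would then agree, and so would the background charges up to sign. The representations $V_k\otimes V_k$ with $k>0$ are irreducible and are distinguished by their lowest weights, so $U(G)'$ is abelian. But $U_0(G)'$ is not abelian, because $V_k\cong V_{-k}$. The second statement follows from the lowest weights of the $V_k$.
\end{proof}

\section{Conclusion and Outlook}

We have shown that unitarity, causality and conformal covariance single out one interaction of a scalar field with background charge, and that this interaction defines a locally covariant theory for every $c>1$. The construction makes no distinction between weak and strong coupling, and the spectrum has the same form in both.

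Our theory is specified by its local algebras. We have not constructed the exponential fields $e^{2\alpha\phi}$ of the interacting theory, or computed their structure constants, for which \cite{Tes1,Tes2} suggest a method. For $c>25$ our spectrum agrees with that of the probabilistic theory \cite{GKRV,BGKRV}, but we have not identified correlation functions with its Euclidean ones. Our S-matrices are defined for finite unions of diamonds, and it would be interesting to know whether smooth cutoff functions can be allowed when $c<25$.

\appendix

\section{Proof of Rigidity}\label{app:rigidity}

Here we prove Proposition~\ref{prop:rigidity}. By covariance we may take $I=(-1,1)$. Let $Z$ be a bounded operator commuting with $\cG_I$. By \eqref{eq:duality} we have $Z\in\cA(I)$, so we may work in the vacuum representation of the current on the line, with the state \eqref{eq:linevacuum}. For smooth real $h$, put $\omega_h=\omega\circ\Ad W(h)$. On $\cA(I)$ this depends only on $h|_I$, and does so continuously in the $C^1$ norm. For $Y\in\cA(I)$ and a polynomial $h(u)=\sum_{k\geq1}t_ku^k$, we write
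\[
 \varphi_Y(t_1,t_2,\dots)=\omega_h(Y).
\]
This is real analytic in any finite set of the variables. We shall show that $\varphi_Z$ is constant. Then $Z-\omega(Z)$ has zero expectation value in all coherent vectors, and so vanishes.

Let $\partial_k=\partial/\partial t_k$ for $k\geq1$ and $\partial_k=0$ for $k\leq0$. For $n\geq-1$, define
\[
 \ell_n=\sum_{k\geq1}kt_k\partial_{k+n}+\frac Q2(n+1)\partial_n-\frac14\sum_{i+j=n}\partial_i\partial_j .
\]
For $n\geq1$, let $\chi_s$ be the flow of a vector field $f$ which equals $u^{n+1}-u^{n-1}$ near $\bar I$. It fixes both endpoints of $I$. We claim that, for all $Y\in\cA(I)$,
\begin{equation}\label{eq:ward}
 \frac d{ds}\Big|_{s=0}\omega_h\big(\Gamma(\chi_s)Y\Gamma(\chi_s)^*\big)=(\ell_n-\ell_{n-2})\varphi_Y .
\end{equation}
Both sides are normal functionals of $Y$. For the left-hand side, this is because the automorphisms are implemented by the stress-energy tensor smeared with $f$, whose domain contains the coherent vectors. For the right-hand side, it is because at a given $h$ the sum is finite, and each term is the expectation value of a single or double commutator of $Y$ with smeared currents. It therefore suffices to take $Y=e^{iX(g)}$. By \eqref{eq:anomalous} and \eqref{eq:linevacuum}, the left-hand side is then $\omega_h(Y)$ multiplied by
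\[
 i\int g\Big(fh'+\frac Q2f'\Big)du+\frac14\iint g(u)g(u')\frac{f(u)-f(u')}{u-u'}\,du\,du' .
\]
As $\partial_k\varphi_Y=i\big(\int gu^k\big)\varphi_Y$ and $\int g=0$, this is the right-hand side of \eqref{eq:ward}.

It follows that $(\ell_n-\ell_{n-2})\varphi_Z=0$ for all $n\geq1$. Give $t_k$ weight $k$, and let $\varphi_d$ be the part of the Taylor series of $\varphi_Z$ which has weight $d$. This is a polynomial, and $\ell_n$ lowers the weight by $n$. Suppose that $\varphi_Z$ is not constant, and let $d\geq1$ be minimal with $\varphi_d\neq0$. Then $\varphi_{d-2}$ is constant or zero, and so
\[
 \ell_n\varphi_d=\ell_{n-2}\varphi_{d-2}=0,\qquad n\geq1 .
\]
Thus $\varphi_d$ is a singular vector of a Fock module. We exclude this using the Calogero--Sutherland operator $\sum_nnt_n\ell_n$ (compare \cite{AMOS}). Equip the polynomials with the inner product for which $\partial_n^*=4nt_n$, and put $K=\sum_{n,k\geq1}nt_n\,kt_k\,\partial_{n+k}$. Then
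\[
 \sum_{n\geq1}nt_n\ell_n=K-K^*+\frac Q8\sum_{n\geq1}(n+1)\partial_n^*\partial_n .
\]
Taking the real part of the expectation value in $\varphi_d$ gives $Q\sum_n(n+1)\|\partial_n\varphi_d\|^2=0$. Since $Q>0$, the polynomial $\varphi_d$ is constant, which is a contradiction. \qed

\section{The Functional Equation}\label{app:functional}

Here we complete the proof of Theorem~\ref{thm:classification}. For a range of real $b$, equation \eqref{eq:functional} was solved by Woronowicz \cite{Wor}. The following argument covers all our values of $b$.

\begin{prop}
Let $F$ be a Borel function on $\R$ with $|F|=1$ which satisfies \eqref{eq:functional}. Then, almost everywhere, $F=1$ or $F=\Phi(\,\cdot+\nu)^{-1}$ for some $\nu\in\R$.
\end{prop}

\begin{proof}
Write $F(z)=\int\hat F(t)e^{2\pi itz}dt$, and use the representation from the proof of Lemma~\ref{lem:oplus}. There
\begin{align*}
 \big(e^{2\pi it(x\oplus y)}\psi\big)(w)&=\frac{\Phi(w+t)}{\Phi(w)}\,\psi(w+t),\\
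 \big(e^{2\pi i\tau'y}e^{2\pi i\tau x}\psi\big)(w)&=e^{2\pi i\tau(w+\tau')+i\pi\tau^2}\psi(w+\tau+\tau').
\end{align*}
Comparing the Schwartz kernels of the two sides of \eqref{eq:functional}, and taking the Fourier transform in $w$, we find
\begin{equation}\label{eq:kernel}
 \hat F(t)\,N(t,\tau)=\hat F(t-\tau)\hat F(\tau).
\end{equation}
Here $N(t,\tau)$ is $e^{-i\pi\tau(2t-\tau)}$ times the Fourier transform of $w\mapsto\Phi(w+t)/\Phi(w)$. It is a distribution in $\tau$ which depends smoothly on $t$, so the product is defined. The formulae for the kernels hold for Schwartz functions $F$, and extend to bounded ones by approximation.

The function $E=1/\Phi$ satisfies \eqref{eq:kernel} by Lemma~\ref{lem:oplus}, and by \textbf{D1} and \textbf{D5} its Fourier transform is smooth and nowhere zero on $\R\setminus\{0\}$. Dividing the two equations, we see that the distribution $g=\hat F/\hat E$ on $\R\setminus\{0\}$ satisfies
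\[
 g(\tau+\tau')=g(\tau)g(\tau')\qquad\text{where }\tau,\ \tau',\ \tau+\tau'\neq0 .
\]
If $g=0$, then $F$ is a bounded polynomial, hence a constant, and \eqref{eq:functional} forces $F=1$. Otherwise, integrating over $\tau'$ against test functions on which $g$ does not vanish shows that $g$ is smooth and extends smoothly across $0$. Therefore $g(\tau)=e^{2\pi i\nu\tau}$ for some $\nu\in\C$.

By \textbf{D2}, \textbf{D3} and \textbf{D5}, $\hat E(t)$ is asymptotic to a multiple of $e^{i\pi t^2}$ as $t\to-\infty$, and to a multiple of $e^{-\pi Qt}$ as $t\to+\infty$. Since $\hat F$ is tempered, we must have $-Q/2\leq\im\nu\leq0$. For these $\nu$, the Fourier transforms of $F$ and $E(\,\cdot+\nu+i0)$ agree away from the origin, so the two differ by a polynomial. The case $\im\nu=-Q/2$ is impossible, because $E(\,\cdot+\nu)$ then has a pole on the real line. In the remaining cases $E(\,\cdot+\nu)$ is bounded, so $F=E(\,\cdot+\nu)+\lambda$ for a constant $\lambda$.

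The curve $z\mapsto E(z+\nu)$ thus lies on the unit circle centred at $-\lambda$. It never vanishes, and as $z\to+\infty$ it is asymptotic to a multiple of $e^{-i\pi(z+\nu)^2}$. So it winds infinitely often around the origin, which must therefore lie inside this circle. In particular the curve does not tend to $0$, and so $\nu$ is real. It then also covers the unit circle centred at $0$, and hence $\lambda=0$.
\end{proof}

\end{document}
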